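\documentclass[10pt,reqno]{article}

\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\ed}{\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\uC}{\underline{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title{\textsc{The Penrose Inequality for the Event Horizon and the Final Bondi Mass}}
\author{Claude}
\date{Autonomous unpublished manuscript}

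\begin{document}

\maketitle

\begin{abstract}
Penrose's argument for his inequality uses two conjectures: weak cosmic censorship, and the convergence of the black hole exterior to Kerr solutions. In this paper, we show that the second is not needed. We consider a four-dimensional spacetime which satisfies the dominant energy condition and has a smooth, predictable, future complete null infinity whose generators have a common past. We prove that the cross-sections of the event horizon have area at most $16\pi M_+^2$, where $M_+$ is the final Bondi mass. We assume no symmetry, smallness or decay in time, and nothing about the number, topology or regularity of the black holes. The proof extends the Ludvigsen--Vickers spinor argument to null hypersurfaces with creases and caustics, and selects the null hypersurface by solving a mass transport problem for its cut at null infinity.
\end{abstract}

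\tableofcontents

\section{Introduction}\label{sec 1}

Hawking proved in \cite{H71} that the area of an event horizon does not decrease (see \cite{CDGH01} for nonsmooth horizons), and deduced a bound on the energy which colliding black holes can radiate. Penrose in \cite{P73} turned this reasoning into a test of cosmic censorship. Both arguments pass through the inequality
\begin{align}
	M_+ \geq \sqrt{\frac{|\Hor\cap\Sigma|}{16\pi}}
	\label{eqn 1.1}
\end{align}
between the final Bondi mass $M_+$ and the area of the event horizon $\Hor$ on a Cauchy hypersurface $\Sigma$. Both obtain it by assuming that the exterior settles down to Kerr solutions. That assumption, the final state conjecture, is open for large data.

Most later work concerns a consequence of \eqref{eqn 1.1} for initial data, in which the horizon area is replaced by the least area needed to enclose a trapped surface. The time symmetric case is due to Huisken and Ilmanen \cite{HI01} and Bray \cite{Br01}. The recent preprints \cite{O26a} \cite{O26b} present proofs for general asymptotically flat data and for a class of hyperboloidal data; see also \cite{BDKS26}. The enclosing area in these results is a lower bound for $|\Hor\cap\Sigma|$, and an event horizon can be large on a slice containing no trapped surface, so they do not directly give \eqref{eqn 1.1}. Inequality \eqref{eqn 1.1} itself was proved in spherical symmetry by Dafermos \cite{D05}. Without symmetry, the implementations of Penrose's argument known to us require information about late times. An and He \cite{AH25} work in perturbative Kerr regimes. Ellithy \cite{E26} bounds the area of an apparent horizon by the final Bondi mass, assuming a regular late time chart up to that horizon, the decay of certain geometric quantities in this chart, and the convergence of the area.

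Our method comes from the study of the Penrose inequality on null hypersurfaces. The argument of Ludvigsen and Vickers \cite{LV83} needs a foliation which starts at the trapped surface and becomes round at infinity, and Bergqvist \cite{B97} pointed out that their foliation need not do so. Sauter \cite{S08} met the same obstacle for the luminosity foliation and the constant mass aspect function foliation. Christodoulou and Sauter proposed to remove it by varying the null hypersurface. Near the Schwarzschild spacetime this programme was carried out by Alexakis \cite{A15} and by Le \cite{L18}, and \cite{L24} gives the global existence and the asymptotic geometry of the constant mass aspect function foliation there. On a fixed null hypersurface there are the conditional results \cite{MS16} \cite{R16}, and the theorem of Wan and Wang \cite{WW26} for null shells in Minkowski spacetime, whose proof uses the Jacobian of the null Gauss map.

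In this paper, we vary the null hypersurface without any smallness assumption, and obtain \eqref{eqn 1.1} without the final state conjecture. The spacetimes we consider are the following.

\begin{definition}[Rough version of definition \ref{def censored}]
A globally hyperbolic spacetime satisfying the dominant energy condition is called censored if it has a smooth future null infinity $\scri$, no singularity is visible from $\scri$, and the generators of $\scri$ are future complete and all have the same past.
\end{definition}

\begin{theorem}[Sketch of main theorem \ref{thm main}]
In a censored spacetime, inequality \eqref{eqn 1.1} holds for the total area of the event horizon on a Cauchy hypersurface.
\end{theorem}

The Schwarzschild spacetime shows that the constant is sharp. The theorem assumes censorship, as a statement about event horizons must, so it does not replace the inequalities for initial data. None of those inequalities is used in the proof. The main steps are as follows.
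\begin{enumerate}[label=\alph*.]
\item
A cut $u=f(x)$ of $\scri$ determines a wave front $N_f$, the boundary of its past. Late wave fronts approach $\Hor$. In section \ref{sec 3} we parameterise them as graphs over finitely many light cones crossing $\Hor$. Following the rays of $N_f$ to infinity transports the area of the horizon to a measure $\nu_f$ on the sphere of directions.

\item
Write the area element of $N_f$ on these cones as $R^2\ed\omega$, where $\ed\omega$ is the solid angle at infinity. If $N_f$ is smooth, the spinor method of \cite{LV82} \cite{LV83} gives
\begin{align}
	\frac12\int R\,\ed\omega \leq 4\pi E(f)+C_0W(f).
	\label{eqn 1.2}
\end{align}
Here $E(f)$ is the Bondi energy, and $W(f)$ is an integral of the inverse redshift of the rays. This yields the sharp bound only if $R$ is constant and $W$ is small. The formulae are in section \ref{sec 4}.

\item
In general $N_f$ has creases and caustics. In section \ref{sec 5} we remove the caustics by replacing $f$ with a maximum of finitely many translates. We then show that the two sides of a crease cancel in the spinor identity, and that each curve where three sheets meet contributes a perfect square. Inequality \eqref{eqn 1.2} for rough cuts follows in section \ref{sec 6}.

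\item
The constancy of $R$ is an equation of Monge--Amp\`ere type for $f$. It takes the place of asymptotic roundness. In section \ref{sec 7.2} we find arbitrarily late weak solutions, by the method used for reflector design in \cite{CKO99}.

\item
Completeness of $\scri$ makes $W$ small on average along a family of cuts moving with speed bounded below, but not necessarily at the solutions in d. We therefore prove a second estimate, in which the Bondi energy bounds the rate of change of $\nu_f$. In section \ref{sec 7.3} we move the cut by a nonlinear diffusion for a short time, during which $\nu_f$ stays almost uniform and $W$ becomes small.
\end{enumerate}

In section \ref{sec 8}, we deduce Hawking's bound on the radiated energy and Penrose's inequality for trapped surfaces with the final Bondi mass.

\section{Censored black hole spacetime}\label{sec 2}

In this section, we state the assumptions and recall the facts about null infinity which we use. We follow the conventions of \cite{PR}, so the signature is $(+,-,-,-)$. Newton's constant is $1$, the cosmological constant is $0$, and $\ed\omega$ is the area element of the unit sphere $\Sph\subset\mathbb{R}^3$.

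\subsection{Definition}

\begin{definition}\label{def censored}
Let $(\M,g)$ be a smooth, connected, oriented, globally hyperbolic four-dimensional spacetime whose energy-momentum tensor $T$ satisfies the dominant energy condition. We call it censored if the following hold.
\begin{enumerate}[label=\Alph*.]
\item Asymptotic flatness. $\M$ is the interior of a manifold with boundary $\bar\M=\M\cup\scri$. For a boundary defining function $\Omega$, the metric $\tilde g=\Omega^2g$ extends to a smooth Lorentzian metric on $\bar\M$, and $\Omega^{-2}T_{ab}$ extends smoothly. The boundary $\scri\cong\mathbb{R}\times\Sph$ is a future null boundary with generators $\mathbb{R}\times\{x\}$.

\item Predictability. $\bar\M$ is strongly causal, and $J^+(K)\cap J^-(K')$ is compact for all compact $K,K'\subset\bar\M$.

\item Completeness. The Bondi time tends to $+\infty$ along every generator of $\scri$, and all generators have the same chronological past.
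\end{enumerate}
The black hole region is $\M\setminus I^-(\scri)$, and its boundary in $\M$ is the event horizon $\Hor$.
\end{definition}

A Bondi frame is a choice of $\Omega$ for which the sections of $\scri$ are unit round spheres, together with coordinates $(u,x)$ on $\scri$ such that $\partial_u=-\tilde\nabla\Omega$. The Bondi time is $u$. We fix a Bondi frame. A continuous function $f$ on $\Sph$ defines the cut $C_f=\{u=f(x)\}$, and we write $C_u$ if $f$ is the constant $u$.

\begin{remark}
The second part of C says that all distant observers have the same event horizon. It holds, for instance, if the metric is uniformly close to the Minkowski metric in a region $r\geq cu$ of Bondi coordinates for large $u$, because timelike curves there can turn through any angle. No estimate uniform in $u$ is assumed in this paper.
\end{remark}

\begin{definition}\label{def admissible}
A smooth spacelike Cauchy hypersurface $\Sigma$ of $\M$ is admissible if the set $\overline{\Sigma\cap I^-(\scri)}\setminus I^-(C_u)$ is compact for large $u$, the closure being taken in $\Sigma$. We write $|\Hor\cap\Sigma|$ for the two-dimensional Hausdorff measure of $\Hor\cap\Sigma$ in $\Sigma$.
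\end{definition}

\subsection{Rays and wave fronts}

We use the standard causality theory of \cite{HE73}. By B, the causal relation on $\bar\M$ is closed. A causal curve from $\M$ to $\scri$ which is not a null geodesic can be made timelike with the same endpoints. In particular $J^-(\scri)\cap\M=I^-(\scri)$.

A \emph{ray} is a null geodesic from a point $p\in\M$ to a point of $\scri\setminus I^+(p)$. It meets $\scri$ transversally. Its tangent covector $l$ is the same for $g$ and $\tilde g$, and we normalise it by $l(\partial_u)=1$ at the endpoint. By the limit curve theorem, the rays with endpoints in given compact subsets of $\M$ and $\scri$ form a compact family. For compact $Z\subset\scri$, the \emph{wave front} of $Z$ is
\begin{align*}
	N_Z=\M\cap J^-(Z)\setminus I^-(Z).
\end{align*}
Every point of $N_Z$ is joined to $Z$ by at least one ray, and this ray lies in $N_Z$ until it reaches $Z$. We abbreviate the subscript $C_f$ to $f$.

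\begin{lemma}\label{lem variation}
Consider a ray from $p$ to $q$. If $p'\in\M$ is near $p$, $q'\in\scri$ is near $q$, and in local coordinates
\begin{align*}
	l(q'-q)-l(p'-p)>C(|p'-p|^2+|q'-q|^2),
\end{align*}
then $q'\in I^+(p')$. The constant $C$ and the neighbourhoods are uniform on compact families of rays.
\end{lemma}
\begin{proof}
Extend $\tilde g$ across $\scri$ and parameterise the ray $\gamma$ affinely for $\tilde g$ on $[0,1]$. Let $\xi$ be the vector field along $\gamma$ which interpolates linearly, in a parallel frame, between $\exp_p^{-1}p'$ and $\exp_q^{-1}q'$. The tangent of the curve $\exp\xi$ has squared length $2\tilde g(\dot\gamma,\xi')+O(|p'-p|^2+|q'-q|^2)$. The first term is constant, and is a positive multiple of $l(\xi(1))-l(\xi(0))$. So the curve is timelike. It is $C^1$-close to $\gamma$, hence meets $\scri$ only at $q'$.
\end{proof}

If $f\in C^1$, the rays from $N_f$ to $C_f$ are orthogonal to $C_f$. They are therefore segments of the null geodesics $\gamma_x$, $x\in\Sph$, where $\gamma_x$ is orthogonal to $C_f$ at $(f(x),x)$ and transversal to $\scri$. Each $\gamma_x$ crosses $\Sigma$ transversally. Hence $N_f\cap J^+(\Sigma)$ lies in a compact subset of $\bar\M$, uniformly for $f$ in a compact subset of $C^1$.

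\begin{remark}\label{rem one end}
If $\Sigma$ has one end, then it is admissible. Indeed, the boundary of $\Sigma\cap I^-(C_u)$ lies in the compact set $N_u\cap\Sigma$. The set $\Sigma\cap J^-(C_u)$ is not compact, since otherwise B would make $\scri\cap J^-(C_u)$ compact. So $\Sigma\setminus I^-(C_u)$ is compact.
\end{remark}

\subsection{Sheets and the Bondi energy}\label{sec 2.3}

Let $f$ be smooth. Near a segment of $\gamma_x$ which reaches $\scri$ and contains no focal point of $C_f$, there is a smooth optical function $U$ with $U=u-f$ on $\scri$, and $l=\ed U$. We call $\{U=0\}$ a \emph{sheet}. We extend $x$ to be constant along the generators of the level sets of $U$, and define $R>0$ by writing the area element of their cross-sections as $\ed A=R^2\ed\omega$. We choose the affine parameter $r$ of $l$ so that $R=r+O(r^{-1})$. By the Raychaudhuri equation $R$ is concave in $r$, so
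\begin{align}
	\partial_rR\geq1,\qquad R\leq r.
	\label{eqn R}
\end{align}

The Bondi energy $E(f)$ is the limit of the Hawking mass of the spheres $\{U=0,\ r=L\}$ as $L\to\infty$, see \cite{H68}. By the mass loss formula, $E(f_2)\leq E(f_1)$ whenever $f_1\leq f_2$, see \cite{G77} and \cite[section 9.9]{PR}. We set $E_+=\lim_{u\to\infty}E(u)$. The \emph{final Bondi mass} $M_+$ is the infimum of $E_+$ over all Bondi frames.

\section{Parameterisation of wave fronts near the event horizon}\label{sec 3}

In this section, we fix an admissible $\Sigma$ with $|\Hor\cap\Sigma|>0$, and introduce the measure $\nu_Z$ and the redshift integral $W(Z)$.

\subsection{Reference cones and the parameterisation function}

The set $\Hor\cap\Sigma$ is compact. Choose a finite set $Q$ of points slightly to its chronological future such that $\Hor\cap\Sigma\subset I^-(Q)$. These points are interior to the black hole region. After discarding redundant points, no two of them are causally related. For $q\in Q$ let $Y_q$ be a small sphere of future null vectors at $q$, with a smooth area element $\ed y$, and put
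\begin{align*}
	Y=\bigsqcup_{q\in Q}Y_q,\qquad P(y,s)=\exp_q(-sy),\qquad k=-\partial_sP,\qquad y\in Y_q,\ 0\leq s\leq1.
\end{align*}
We take the points close enough to $\Sigma$, and scale the spheres, so that three conditions hold. The map $P$ embeds $Y_q\times(0,1]$ in $\partial J^-(q)$. The set $\partial J^-(q)\cap J^+(\Sigma)$ is contained in $P(Y_q\times[0,\frac12))$. The area element $\A(y,s)\ed y$ of the cone is increasing in $s$. Since the cone is null, this is the area element of any of its cross-sections.

For compact $Z\subset\scri$, define the parameterisation function
\begin{align*}
	s_Z(y)=\min\big(\{s:P(y,s)\in J^-(Z)\}\cup\{1\}\big).
\end{align*}
Then $P(y,s_Z(y))\notin I^-(Z)$. If $s_Z(y)<1$, we call a ray from $P(y,s_Z(y))$ to $Z$ a \emph{$Z$-ray of $y$}. A null geodesic tangent to $k$ enters the black hole region, so it does not reach $\scri$. Consequently $P(y,s)\in I^-(Z)$ for $s>s_Z(y)$, and every $Z$-ray has positive \emph{redshift}
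\begin{align*}
	z=l(k)>0.
\end{align*}
By compactness, $z^{-1}$ is bounded as long as $Z$ stays in a compact subset of $\scri$.

\begin{lemma}\label{lem s}
The function $s_Z(y)$ is continuous in $(Z,y)$, with the Hausdorff topology on $Z$. For each $Z$, almost every $y$ with $s_Z(y)<1$ has exactly one $Z$-ray.
\end{lemma}
\begin{proof}
Lower semicontinuity follows because the causal relation is closed. Take a $Z$-ray of $y$ with endpoint $\zeta$. If $y'$ is near $y$ and $Z'$ contains a point $\zeta'$ near $\zeta$, lemma \ref{lem variation} gives
\begin{align}
	s_{Z'}(y')\leq s_Z(y)+\frac{l(\partial_yP)(y'-y)-l(\zeta'-\zeta)}{z}+C(|y'-y|^2+|\zeta'-\zeta|^2).
	\label{eqn support}
\end{align}
This proves upper semicontinuity. With $Z'=Z$ and $\zeta'=\zeta$, it shows that $s_Z$ is locally semiconcave where $s_Z<1$, hence differentiable almost everywhere there. At a point of differentiability, $l(\partial_yP)/l(k)=\ed s_Z$. This determines the direction of the null covector $l$.
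\end{proof}

\subsection{Area measure and redshift integral}

The functions $s_u$ decrease to a limit $s_\infty$ as $u\to\infty$. The following lemma is a version of the area theorem, and we prove it in appendix \ref{appen area}.

\begin{lemma}\label{lem area}
Let $0<A<|\Hor\cap\Sigma|$. For all sufficiently large $u_0$, we have $N_f\cap\Sigma\subset I^-(Q)$ for every $f\geq u_0$, and
\begin{align*}
	A_0:=\int_{Y_0}\A(y,s_\infty(y))\,\ed y\geq A,
	\qquad\text{where }
	Y_0=\{y:P(y,s_{u_0}(y))\in J^+(\Sigma)\setminus I^-(Q)\}.
\end{align*}
\end{lemma}

We fix $A$ and such a $u_0$, and set
\begin{align*}
	E_0=E(u_0),\qquad C_0=\max\partial_s\A,\qquad \ed\nu=\A(y,s_\infty(y))\,\ed y\ \text{ on }Y_0.
\end{align*}
If $f>u_0$ and $y\in Y_0$, then $P(y,s_f(y))$ lies in $N_f\cap J^+(\Sigma)\setminus I^-(Q)$, and on only one of the cones. The area element $\ed A=\A(y,s_f(y))\ed y$ of this part of $N_f$ satisfies $\ed\nu\leq\ed A$.

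\begin{definition}
Let $Z\subset\scri$ be compact with $s_Z\leq s_{u_0}$. Let $x_Z(y)\in\Sph$ be the direction in which the $Z$-ray of $y$ ends. Define
\begin{align*}
	\nu_Z=(x_Z)_*\nu,\qquad W(Z)=\int_{\{s_Z<1\}}\frac{1-s_Z}{z}\,\ed y.
\end{align*}
\end{definition}

\begin{lemma}\label{lem W}
The measure $\nu_Z$, in the weak topology, and the number $W(Z)$ depend continuously on $Z$. If $f\geq u_0$ and $h>0$ are continuous, then
\begin{align}
	(\min h)\int_0^\tau W(f+th)\,\ed t\leq\int_Y(s_f-s_{f+\tau h})\,\ed y.
	\label{eqn W}
\end{align}
\end{lemma}
\begin{proof}
If $Z_n\to Z$ and $y$ has a unique $Z$-ray, then the $Z_n$-rays of $y$ converge to it, by compactness. The first claim follows by dominated convergence. Applying \eqref{eqn support} with $y'=y$ and with $\zeta'$ on the generator of $\scri$ through $\zeta$, we see that the decreasing function $t\mapsto s_{f+th}(y)$ has upper right derivative at most $-(\min h)/z$ wherever it is less than $1$. Integration gives \eqref{eqn W}.
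\end{proof}

\subsection{Semiconcave envelope}

\begin{lemma}\label{lem envelope}
Let $u_0\leq u_1<u_2$, and let $Z\subset\{u\leq u_2\}$ be compact with $s_Z\leq s_{u_1}$. There is a function $f:\Sph\to[u_1,u_2]$, semiconcave with a constant independent of $Z$, such that $\nu_f=\nu_Z$ and $W(f)=W(Z)$.
\end{lemma}
\begin{proof}
The compact set $S=\{P(y,s_Z(y)):y\in Y\}$ is disjoint from $I^-(Z)$ and from $I^-(C_{u_1})$. Put
\begin{align*}
	f(x)=\min\big(\{u:(u,x)\in J^+(S)\}\cup\{u_2\}\big).
\end{align*}
Then $f\geq u_1$, $f$ is lower semicontinuous, and $C_f\cap I^+(S)=\emptyset$. Where $f(x)<u_2$, there is a ray from $S$ to $(f(x),x)$, and lemma \ref{lem variation} with $p'=p$ gives a quadratic upper support of $f$ with uniform constants. So $f$ is uniformly semiconcave. Since $C_f\cap I^+(S)=\emptyset$, we have $s_f\geq s_Z$. Since $Z\cap I^+(S)=\emptyset$, the endpoint of every $Z$-ray lies on $C_f$. Hence $s_f=s_Z$ and every $Z$-ray is a $C_f$-ray. Lemma \ref{lem s} completes the proof.
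\end{proof}

\section{Formulae on a smooth sheet}\label{sec 4}

In this section, we recall the spinor identity on a sheet and prove two estimates along a single generator.

\subsection{Adapted spinors}

The manifold $\M$ is parallelisable, so we may fix a spin structure. Write $[\psi,\chi]=\psi_A\chi^A$. On a sheet take a spin frame with $[o,\iota]=1$, $l=o\bar o$, $m=o\bar\iota$, $n=\iota\bar\iota$, and write $D=\nabla_l$, $\delta=\nabla_m$. The Newman--Penrose coefficients we need are given by
\begin{align*}
	\bar\delta o=\alpha o-\rho\iota,\qquad \delta o=\beta o-\sigma\iota,\qquad \delta\iota=\mu o-\beta\iota.
\end{align*}
By \eqref{eqn R}, $\rho=-DR/R<0$. Along a generator we take $o$ and $\iota$ parallel. On a cross-section we instead choose $\iota$ so that $m$ is tangent, and then $2\mu$ is the expansion of $n$.

We combine the two spherical harmonics of spin weight $\frac12$ and degree $\frac12$ into one function $\varphi$ with values in $\mathbb{C}^2$. They can be normalised so that
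\begin{align}
	|\varphi|=1,\qquad\eth\varphi=0,\qquad\bar\varphi\cdot\eth'\varphi=0,\qquad|\eth'\varphi|^2=\tfrac12.
	\label{eqn phi}
\end{align}
Parallel transport of $o$ to $\scri$ determines a spin frame of $\Sph$ at $x$, and we also write $\varphi$ for the value of the harmonics in this frame. Then $D\varphi=0$, and a change of phase of $o$ multiplies $\varphi$ by the same phase. Note that $\varphi$ depends smoothly on the null geodesic and on $o$, and does not otherwise depend on the sheet.

Let $\psi$ be a pair of spinor fields, with components $\psi_0=[\psi,o]$ and $\psi_1=[\psi,\iota]$ in $\mathbb{C}^2$. The sum $X=\psi\cdot\bar\psi$ of the two flagpoles is future causal. We call $\psi$ \emph{adapted} if $\psi_0=\varphi$, and then put
\begin{align*}
	a=[\bar\delta\psi,o]=a_0+\rho\psi_1,\qquad b=D\psi_1,\qquad c=[\delta\psi,o]=c_0+\sigma\psi_1,
\end{align*}
where $a_0=(\bar\delta-\alpha)\varphi$ and $c_0=(\delta-\beta)\varphi$. The Newman--Penrose equations give
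\begin{align}
	D\rho=\rho^2+|\sigma|^2+\Phi_{00},\quad
	Da_0=\rho a_0+\bar\sigma c_0-\Phi_{10}\varphi,\quad
	Dc_0=\rho c_0+\sigma a_0-\Psi_1\varphi.
	\label{eqn NP}
\end{align}

We use two standard properties of the Nester--Witten two-form of $\psi$, see \cite{LV82} and \cite[section 9.10]{PR}. First, its restriction to a spacelike surface with null normals $l,n$ is $\Theta(\psi)\ed A$, where
\begin{align}
	\Theta(\psi)=\re\big(\bar\psi_1\cdot[\bar\delta\psi,o]-\bar\psi_0\cdot[\delta\psi,\iota]\big).
	\label{eqn Theta}
\end{align}
This depends only on the values of $\psi$ on the surface, and it changes sign when $l$ and $n$ are exchanged. Second, for adapted $\psi$, the exterior derivative of its restriction to the sheet is $\Gamma(\psi)\,\ed r\wedge\ed A$, where
\begin{align}
\begin{aligned}
	\Gamma(\psi)&=|c|^2-|a|^2+2\re(\bar a\cdot b)+4\pi T(l,X),\\
	4\pi T(l,X)&=\Phi_{00}|\psi_1|^2-2\re(\Phi_{10}\,\varphi\cdot\bar\psi_1)+4\pi T(l,n).
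\end{aligned}
	\label{eqn Gamma}
\end{align}
The Ludvigsen--Vickers spinor $\psi^\circ$ is the adapted spinor with $a=0$. It does not depend on the choice of $\iota$, and $\Gamma(\psi^\circ)\geq0$ by the dominant energy condition.

\begin{lemma}\label{lem change}
Let $\psi=\psi^\circ+\lambda o$, where $\lambda$ has values in $\mathbb{C}^2$. On a cross-section $S$ and along a generator respectively,
\begin{align}
	\Theta(\psi^\circ)&=\Theta(\psi)+|\rho||\lambda|^2+\re\dv_S\big((\bar\varphi\cdot\lambda)m\big),
	\label{eqn change Theta}\\
	\Gamma(\psi)&=\Gamma(\psi^\circ)+R^{-2}D(R^2\rho|\lambda|^2).
	\label{eqn change Gamma}
\end{align}
If $\psi_1=0$ on $S$, then $\Theta(\psi)=\mu$ and $|\rho||\lambda|^2=|a_0|^2/|\rho|$.
\end{lemma}
\begin{proof}
We have $a=\rho\lambda$, $[\delta\psi,\iota]=(\delta+\beta)\psi_1-\mu\varphi$ and $\dv_Sm=\beta-\bar\alpha$. So \eqref{eqn Theta} becomes
\begin{align*}
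	\Theta(\psi)=\frac{|a|^2-|a_0|^2}{\rho}+\mu-\re\dv_S\big((\bar\varphi\cdot\psi_1)m\big),
\end{align*}
which gives the claims on $S$. The part of $\Gamma(\psi)$ quadratic in $\lambda$ is $(|\sigma|^2-\rho^2+\Phi_{00})|\lambda|^2+\rho D|\lambda|^2$, which is the last term of \eqref{eqn change Gamma}. The linear part is
\begin{align*}
	2\re\,\bar\lambda\cdot(\bar\sigma c^\circ+\rho b^\circ+\Phi_{00}\psi_1^\circ-\Phi_{10}\varphi).
\end{align*}
By \eqref{eqn NP}, the bracket equals $D(a_0+\rho\psi_1^\circ)=0$.
\end{proof}

\subsection{Asymptotics at null infinity}

The expansions in \cite{NU62} and \cite[section 9.8]{PR} hold in a parallel frame for which $n\to\partial_u$ at $\scri$. They state that $\rho=-r^{-1}+O(r^{-3})$ and $\sigma=O(r^{-2})$, and that $\alpha$, $\beta$ and the angular part of $m$ equal $r^{-1}$ times their values on the unit sphere, up to $O(r^{-2})$. Moreover $\delta r=O(r^{-1})$ and $\mu=O(r^{-1})$. With \eqref{eqn phi} and assumption A we obtain
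\begin{align}
	a_0=r^{-1}\eth'\varphi+O(r^{-2}),\qquad c_0=O(r^{-2}),\qquad\psi_1^\circ=O(1),\qquad\Gamma(\psi^\circ)=O(r^{-4}).
	\label{eqn asymp}
\end{align}
All these estimates are uniform for $f$ in a compact subset of $C^\infty$.

Along a fixed generator $\varphi$ is a constant unit vector, and we use the superscript $\perp$ for the component in $\mathbb{C}^2$ orthogonal to it. By \eqref{eqn NP}, $R^2(|a_0^\perp|^2-|c_0^\perp|^2)$ is constant. Evaluating it at infinity gives
\begin{align}
	R^2(|a_0^\perp|^2-|c_0^\perp|^2)=\tfrac12.
	\label{eqn Wronskian}
\end{align}

\begin{lemma}\label{lem Bondi}
On the spheres $S_L=\{U=0,\ r=L\}$ we have
\begin{align*}
	\lim_{L\to\infty}\int_{S_L}\Big(\frac{|a_0|^2}{|\rho|}+\mu\Big)\ed A=4\pi E(f).
\end{align*}
\end{lemma}
\begin{proof}
Making $m$ tangent to $S_L$ changes $a_0$ by $O(r^{-2})\varphi$. By \eqref{eqn asymp} and \eqref{eqn Wronskian}, $R^2|a_0|^2=\frac12+O(r^{-2})$. So the integral is $2\pi L+\int\mu\,\ed A+O(L^{-1})$. The Hawking mass is
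\begin{align*}
	\sqrt{\frac{|S_L|}{16\pi}}\Big(1-\frac1{2\pi}\int_{S_L}\rho\mu\,\ed A\Big)=\frac L2+\frac1{4\pi}\int_{S_L}\mu\,\ed A+O(L^{-1}),
\end{align*}
and the lemma follows.
\end{proof}

\subsection{Estimates along a generator}

Let $p$ be a point of a sheet, and let $k=o_k\bar o_k$ be a future null vector at $p$ with $z=l(k)>0$. There is exactly one adapted spinor at $p$ which is proportional to $o_k$. Write it as $\psi^\circ+\lambda o$, and define
\begin{align}
	F=(R^2|\rho||\lambda|^2)(p)+\int_{r(p)}^\infty\Gamma(\psi^\circ)R^2\,\ed r.
	\label{eqn F}
\end{align}
This will be the contribution of the generator to $4\pi E(f)$, per unit solid angle.

\begin{lemma}\label{lem F}
$F\geq\frac12R(p)$.
\end{lemma}
\begin{proof}
Both terms of \eqref{eqn F} are sums of nonnegative contributions from the component along $\varphi$ and the component $\perp$. We keep only the latter. For this component $\psi_0$ vanishes along the generator, and $\psi^{\circ\perp}=\zeta o$ with $\zeta=-a_0^\perp/\rho$. The component $\perp$ of the spinor proportional to $o_k$ is zero, so $\lambda^\perp=-\zeta$ at $p$. Put $B=R^2|\rho||\zeta|^2=-R^2|a_0^\perp|^2/\rho$. By \eqref{eqn NP} and \eqref{eqn Wronskian},
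\begin{align*}
	DB=R^2\big(|c_0^\perp+\sigma\zeta|^2+\Phi_{00}|\zeta|^2\big)+\tfrac12.
\end{align*}
The first term on the right is the contribution of the component $\perp$ to $R^2\Gamma(\psi^\circ)$. Since $B=r/2+O(r^{-1})$, we obtain
\begin{align*}
	F\geq B(p)+\int_{r(p)}^\infty(DB-\tfrac12)\,\ed r=\tfrac12r(p),
\end{align*}
and \eqref{eqn R} completes the proof.
\end{proof}

\begin{lemma}\label{lem motion}
Let $h>0$ be smooth on $\Sph$. Let $p(t)$ be the point near $p$ where the sheet of $f+th$ meets a fixed curve through $p$ with tangent $k$, and let $x(t)$ be the direction in which the generator through $p(t)$ ends. Then
\begin{align*}
	\frac{\ed}{\ed t}\Big|_{t=0}\frac1{h(x(t))}\leq\frac{2F}{R(p)^2}.
\end{align*}
\end{lemma}
\begin{proof}
Let $U^t$ and $x^t$ be the optical function and the direction map of $f+th$, and put $\xi^t=1/h(x^t)$. At $t=0$ we have $\partial_tU=-h(x)$, since both sides are constant along generators and agree on $\scri$. Hence $\dot p=hk/z$, and the derivative to be estimated is $\partial_t\xi+hz^{-1}k(\xi)$ at $p$.

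Differentiating $g(\nabla U^t,\nabla\xi^t)=0$ gives $D(\partial_t\xi)=2|\delta\log h|^2$. As $\partial_t\xi=0$ on $\scri$,
\begin{align}
	\partial_t\xi(p)=-2\int_{r(p)}^\infty|\delta\log h|^2\,\ed r.
	\label{eqn xi}
\end{align}

Extend the adapted spinor proportional to $o_k$ from $p$ along the generator by the equation $b=2a$. This equation reads $D(R^2\psi_1)=\psi_1^\circ DR^2$, so $\psi_1$ is bounded. The vector
\begin{align*}
	X=|\psi_1|^2l-(\bar\varphi\cdot\psi_1)m-(\varphi\cdot\bar\psi_1)\bar m+n
\end{align*}
equals $k/z$ at $p$, and $X(\xi)\to0$ at infinity. Since $D\xi=0$, we have $D(X(\xi))=V(\xi)$ with $V=\nabla_lX-\nabla_Xl$. Here $g(V,l)=0$. Using the symmetry of $\nabla l$, the formula $\delta l=(\beta+\bar\alpha)l-\rho m-\sigma\bar m$, and $\delta|\varphi|^2=0$, we find
\begin{align*}
	g(V,m)=\varphi\cdot\bar b-g(\delta l,X)=\bar\varphi\cdot c+\varphi\cdot(\bar a+\bar b).
\end{align*}
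Thus $h|V(\xi)|\leq2(|c|+3|a|)|\delta\log h|$. Adding \eqref{eqn xi}, the derivative in the lemma is at most
\begin{align*}
	\frac12\int_{r(p)}^\infty(|c|+3|a|)^2\,\ed r
	\leq2\int_{r(p)}^\infty(|c|^2+3|a|^2)\,\ed r
	\leq\frac2{R(p)^2}\int_{r(p)}^\infty\Gamma(\psi)R^2\,\ed r.
\end{align*}
The last step uses $b=2a$ in \eqref{eqn Gamma} and the monotonicity of $R$. By \eqref{eqn change Gamma} and $\rho<0$, the last integral is at most $F$.
\end{proof}

\section{Energy inequality on a piecewise smooth wave front}\label{sec 5}

In this section, we approximate the wave front of a smooth cut by one made of finitely many smooth sheets, and integrate the spinor identity over the approximation.

\subsection{Approximation without caustics}

\begin{construction}\label{constr}
Let $f>u_0$ be smooth and let $\varepsilon,\vartheta>0$ be small. Choose a finite $\vartheta$-dense set $\{x_i\}\subset\Sph$ and constants $e_i$ with $|e_i|<\varepsilon\vartheta^2$. Define
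\begin{align*}
	f_i(x)=f(x)+\varepsilon(x\cdot x_i-1)+e_i,\qquad f^\varepsilon=\max_if_i.
\end{align*}
\end{construction}

If $f^\varepsilon(x)=f_i(x)$, then $|x-x_i|\leq3\vartheta$. If this holds for two indices $i\neq j$, then $\ed f_i\neq\ed f_j$ at $x$, because $x_i$ and $x_j$ have different projections to the tangent plane at $x$. A ray from $N_{f^\varepsilon}$ to a point of $C_{f^\varepsilon}\cap C_{f_i}$ is orthogonal to $C_{f_i}$. So every ray from $N_{f^\varepsilon}$ to $C_{f^\varepsilon}$ has exactly one index $i$.

\begin{lemma}\label{lem sheets}
Fix $\varepsilon$, and let $f$ range over a compact subset of $C^\infty$. If $\vartheta$ is sufficiently small, the following holds for every $p\in N_{f^\varepsilon}\cap J^+(\Sigma)$. For each $i$ there is at most one ray of index $i$ from $p$ to $C_{f^\varepsilon}$, and it contains no focal point of $C_{f_i}$, even at $p$. Near $p$,
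\begin{align*}
	N_{f^\varepsilon}=\{\min_iU_i=0\},
\end{align*}
where $U_i$ is the optical function of $f_i$ along that ray, and $i$ runs over the indices which occur at $p$.
\end{lemma}
\begin{proof}
Suppose that the first claim fails along a sequence $\vartheta\to0$. The cuts $f_i$ form a relatively compact family in $C^\infty$, so the claim holds in a fixed neighbourhood of $\scri$. Passing to a subsequence, we may assume that the given cuts converge to a limit $f$, that $p\to p_0\in\M$, and that $x_i\to x_0$. Then $f^\varepsilon\to f$ uniformly, so $p_0\in N_f$. All rays of index $i$ from $p$ converge to the segment of $\gamma_{x_0}$ starting at $p_0$. Also $f_i$ converges smoothly to $\tilde f=f+\varepsilon(x\cdot x_0-1)$.

Consider the index form of $C_f$ along this segment, for the metric $\tilde g$, on vector fields orthogonal to $l$ and vanishing at $p_0$, modulo $l$. It is semidefinite because $p_0\notin I^-(C_f)$. The cut $C_{\tilde f}$ touches $C_f$ from the past, and the Hessians differ by $\varepsilon$ times the round metric. Hence the index form of $C_{\tilde f}$ is obtained by adding a definite form, of the same sign, in the value of the field at $\scri$. A field on which the sum vanishes is a Jacobi field of $C_f$ which is zero at $\scri$, so it is zero. The sum is therefore definite, and $C_{\tilde f}$ has no focal point on the closed segment. By the inverse function theorem, for $f_i$ close to $\tilde f$ the orthogonal geodesics near this segment have no focal points and do not meet one another. This is a contradiction.

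Rays from points of $N_{f^\varepsilon}$ near $p$ are close to rays from $p$, so these points lie on the sheets $\{U_i=0\}$. As $\{U_i\leq0\}\subset J^-(C_{f^\varepsilon})$, the last claim follows.
\end{proof}

On the reference cones the sheet $i$ is locally a smooth graph $s=G_i(y)$, and $s_{f^\varepsilon}=\min_iG_i$ near $Y_0$. Let $Y_{ij}\subset Y_0$ be the set where the sheets $i$ and $j$ both attain the minimum, and let $z_i,z_j$ be their redshifts. Gradients, the length element $\ed\ell$ and the area element $\ed A$ on $Y_0$ refer to the metric induced by $y\mapsto P(y,s_{f^\varepsilon}(y))$. We evaluate $F$ and $R$ at these points, with $k=-\partial_sP$.

\subsection{Energy inequality}

\begin{proposition}\label{prop energy}
Let $\eta>0$, and let $f>u_0$ range over a compact subset of $C^\infty$. If $\varepsilon$ is sufficiently small, and then $\vartheta$ is sufficiently small, we have for each $f$ and almost all $(e_i)$
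\begin{align}
	\int_{Y_0}\frac{F}{R^2}\,\ed A
	+\sum_{i<j}\int_{Y_{ij}}\frac{(z_i^{-1/2}-z_j^{-1/2})^2}{|\nabla(G_i-G_j)|}\,\ed\ell
	\leq4\pi E_0+C_0W(f^\varepsilon)+\eta.
	\label{eqn energy}
\end{align}
\end{proposition}

\begin{proof}
We apply Stokes' theorem to each sheet and sum the boundary terms.

\medskip\noindent\textbf{\textit{a. The domain.}}
By B, a point of $\gamma_x$ close to $\scri$ can reach $C_f$ only within a small neighbourhood of $(f(x),x)$. So for large $L$ the sphere $S_L$ of lemma \ref{lem Bondi} lies in a smooth part of $N_f$, far from the cones. Fix $L$ so large that the integral in that lemma is at most $4\pi E_0+\eta/3$, and that the integrals of $\Gamma(\psi^\circ)R^2$ over $r\geq L/2$ are at most $\eta/12\pi$ for all the cuts $f_i$. Let $\uC$ be a short piece of the incoming null hypersurface through $S_L$. Let $N'$ be the part of $N_{f^\varepsilon}\cap J^+(\Sigma)$ which lies outside $I^-(Q)$ and before $\uC$. It is compact, and it is disjoint from $\Sigma$ by lemma \ref{lem area}.

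We treat the cones and $\uC$ in the same notation as the sheets. A cone has the index $q\in Q$, and $\uC$ has the index $*$. Each hypersurface $j$ has a local defining function $U_j$, whose gradient on it is a future null vector $l_j=o_j\bar o_j$, with $l_q=k$. For a sheet, $\varphi_j$ is the value of $\varphi$, and we set
\begin{align*}
	\varphi_q=\varphi_*=0,\qquad[ij]=[o_i,o_j],\qquad\Lambda_{ij}=g(l_i,l_j)=|[ij]|^2.
\end{align*}
Different hypersurfaces through a point of $N'$ have different null directions. Three different null directions are linearly independent, so any two or three of the hypersurfaces meet transversally. Changing $e_i$ changes $U_i$ by a constant. By Sard's theorem, for almost all $(e_i)$ only finitely many points of $N'$ lie on four or more of the hypersurfaces.

We denote by $N_i$, $S_{ij}$ and $S_{ijk}$ the parts of $N'$ lying on the hypersurfaces named by the indices. On the sheet $i$, the hypersurface $j$ is locally a graph $r=r_j(x)$, and
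\begin{align*}
	N_i=\{\max_{j\neq *}r_j\leq r\leq r_*\}.
\end{align*}
So $N_i$ has piecewise smooth boundary, and for the Ludvigsen--Vickers spinor $\psi_i^\circ$ of the sheet,
\begin{align}
	\int_{S_{i*}}\Theta(\psi_i^\circ)\,\ed A=\int_{N_i}\Gamma(\psi_i^\circ)\,\ed r\,\ed A+\sum_{j\neq *}\int_{S_{ij}}\Theta(\psi_i^\circ)\,\ed A.
	\label{eqn Stokes}
\end{align}

\medskip\noindent\textbf{\textit{b. The surface terms.}}
On $S_{ij}$ there is a unique pair of spinors $\psi_{ij}=\psi_{ji}$ with
\begin{align*}
	[\psi_{ij},o_i]=\varphi_i,\qquad[\psi_{ij},o_j]=\varphi_j.
\end{align*}
Write $\psi_{ij}=\psi_i^\circ+\lambda_{ij}o_i$ and insert \eqref{eqn change Theta} in every surface integral of \eqref{eqn Stokes}. If $j$ is a sheet, then $\Theta(\psi_{ij})$ occurs once for $N_i$ and once for $N_j$, with the null normals exchanged. These two terms cancel in the sum over all sheets. If $j$ is a cone or $\uC$, then $\psi_{ij}$ is proportional to $o_j$, and $\Theta(\psi_{ij})=\mu$.

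\medskip\noindent\textbf{\textit{c. The curve terms.}}
The divergences in \eqref{eqn change Theta} give integrals over the curves $S_{ijk}$. Suppose first that $j,k\neq *$. Modulo $l_i$, the outward conormal of $S_{ij}$ points along $\nabla(r_k-r_j)$, and that of $S_{ik}$ is its opposite. So $N_i$ contributes
\begin{align}
	\re\big[\bar\varphi_i\cdot(\lambda_{ij}-\lambda_{ik})\,\delta(r_k-r_j)\big]\frac{\ed\ell}{|\nabla(r_k-r_j)|}
	\label{eqn curve}
\end{align}
to the right side of \eqref{eqn Stokes}. Introduce
\begin{align*}
	\Delta_{ijk}=[jk]\varphi_i+[ki]\varphi_j+[ij]\varphi_k,
	\qquad
	\ed v_{ijk}=\frac{\ed\ell}{\Lambda_{ij}\Lambda_{ik}|\nabla(r_k-r_j)|}.
\end{align*}
By the coarea formula, $\ed v_{ijk}$ is the spacetime volume element divided by $\ed U_i\,\ed U_j\,\ed U_k$, so it is symmetric in the three indices. We use the identity $[jk]o_i+[ki]o_j+[ij]o_k=0$ twice. Pairing it with $\psi_{ij}$, and using $\psi_{ij}-\psi_{ik}=(\lambda_{ij}-\lambda_{ik})o_i$, gives
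\begin{align*}
	\lambda_{ij}-\lambda_{ik}=-\frac{\Delta_{ijk}}{[ij][ik]}.
\end{align*}
Pairing it with the second spinor $\iota$ of the frame of the sheet $i$ gives
\begin{align*}
	\overline{\delta(r_k-r_j)}=\frac{g(\bar m,l_j)}{\Lambda_{ij}}-\frac{g(\bar m,l_k)}{\Lambda_{ik}}
	=\frac{[\iota,o_j]}{[ij]}-\frac{[\iota,o_k]}{[ik]}=-\frac{[jk]}{[ij][ik]}.
\end{align*}
Therefore \eqref{eqn curve} equals $\re(\overline{[jk]\varphi_i}\cdot\Delta_{ijk})\,\ed v_{ijk}$. This expression vanishes when $i$ is a cone. Summing over the cyclic permutations of the indices, the total contribution of the curve is
\begin{align*}
	|\Delta_{ijk}|^2\,\ed v_{ijk}\geq0.
\end{align*}
Along $S_{ij*}$, the conormals of $S_{ij}$ and $S_{i*}$ both point along $\nabla(r_j-r_*)$. The same calculation then gives $|\Delta_{ij*}|^2\ed v_{ij*}$ on the left side of \eqref{eqn Stokes}. We have proved the identity
\begin{align}
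\begin{aligned}
	&\sum_i\int_{S_{i*}}\Big(\frac{|a_0|^2}{|\rho|}+\mu\Big)\ed A+\sum_{i<j}\int_{S_{ij*}}|\Delta_{ij*}|^2\ed v_{ij*}-\sum_{i,q}\int_{S_{iq}}\mu\,\ed A\\
	&\quad=\sum_i\int_{N_i}\Gamma(\psi_i^\circ)\,\ed r\,\ed A+\sum_i\sum_{j\neq *}\int_{S_{ij}}|\rho_i||\lambda_{ij}|^2\ed A+\sum_{\{i,j,k\}\not\ni *}\int_{S_{ijk}}|\Delta_{ijk}|^2\ed v_{ijk}.
\end{aligned}
	\label{eqn identity}
\end{align}

\medskip\noindent\textbf{\textit{d. The right side of \eqref{eqn identity}.}}
All its terms are nonnegative. The ray from a point of $S_{iq}$ stays in $N_i$ until it reaches $\uC$, and it does not meet the cones again. So the first two sums are at least $\int_{Y_0}FR^{-2}\ed A-\eta/3$, by \eqref{eqn F} and the choice of $L$. Computing $\ed v_{ijq}$ on the cone, we have
\begin{align}
	|\Delta_{ijq}|^2\ed v_{ijq}=\Big|\frac{\varphi_i}{[iq]}-\frac{\varphi_j}{[jq]}\Big|^2\frac{\ed\ell}{|\nabla(G_i-G_j)|}.
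	\label{eqn edge}
\end{align}
Since $|\varphi_i/[iq]|=z_i^{-1/2}$, the third sum dominates the sum in \eqref{eqn energy}.

\medskip\noindent\textbf{\textit{e. The left side of \eqref{eqn identity}.}}
On $S_{iq}$ we have $n=k/z$, so $-\mu\,\ed A=\partial_s\A\,\ed y/(2z)$. As $s<\frac12$ there, the last term is at most $C_0W(f^\varepsilon)$.

Near $S_L$, every sheet converges smoothly to $N_f$ as $\varepsilon\to0$. So the first sum is at most $4\pi E_0+\eta/3+O(\varepsilon)$. In a future directed affine parameter on $\uC$, the sheets are graphs $\hat G_i$ over $S_L$ with $\|\hat G_i\|_{C^2}=O(\varepsilon)$, and $N'\cap\uC$ is the graph of $\max_i\hat G_i$. The distributional Laplacian of this maximum has total mass zero, hence
\begin{align*}
	\sum_{i<j}\int_{S_{ij*}}|\nabla(\hat G_i-\hat G_j)|\,\ed\ell=O(\varepsilon).
\end{align*}
At a given point of $\uC$, the vector $\varphi_i/[i*]$ is a smooth function of the direction of $l_i$, and thus of $\nabla\hat G_i$. This function does not depend on $i$. So $|\varphi_i/[i*]-\varphi_j/[j*]|\leq C|\nabla(\hat G_i-\hat G_j)|$. By the analogue of \eqref{eqn edge} on $\uC$, the second sum is $O(\varepsilon)$. The constants do not depend on $\vartheta$, and \eqref{eqn energy} follows for small $\varepsilon$.
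\end{proof}

\begin{remark}
On a spherically symmetric cone in the Schwarzschild spacetime of mass $M$, cut off at area radius $R$, we have $F=R/2$ and $-\int\mu\,\ed A=2\pi R(1-2M/R)$. The identity reads $4\pi M+2\pi R(1-2M/R)=2\pi R$, and the redshift term vanishes at the horizon.
\end{remark}

\section{Estimates of the transported area measure}\label{sec 6}

In this section, we pass to the limit in proposition \ref{prop energy} and obtain two estimates for $\nu_f$ which hold for rough cuts.

\subsection{Estimate of the density}

\begin{proposition}\label{prop density}
Let $f>u_0$ be semiconcave, and let $\varrho\,\ed\omega$ be the absolutely continuous part of $\nu_f$. Then
\begin{align*}
	\frac12\int_{\Sph}\sqrt\varrho\,\ed\omega\leq4\pi E_0+C_0W(f).
\end{align*}
\end{proposition}
\begin{proof}
We first find $\tilde f\in C^2$, uniformly as close to $f$ as we wish, with $\tilde f\leq f$ and with equality on a compact set $K$ of almost full measure. By the theorems of Alexandrov, Lusin and Egorov (see \cite{EG92}), there is such a $K$ on which $f$ has a continuous second order Taylor expansion with uniform remainder. Whitney's extension theorem gives a $C^2$ function which differs from $f$ by $o(\operatorname{dist}(\cdot,K)^2)$. We subtract a nonnegative $C^2$ function which vanishes on $K$ and dominates this difference. Finally we take a regularised maximum with a smooth function lying just below $f$.

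Let $Y_K$ be the set of $y\in Y_0$ which have unique rays for both $f$ and $\tilde f$ and satisfy $x_f(y)\in K$. For these $y$ the ray for $f$ is also the ray for $\tilde f$. So it is the geodesic $\gamma_x$ orthogonal to $C_{\tilde f}$ at $x=x_f(y)$. A ray meets $\partial J^-(Q)$ at most once, so $x_f$ is injective on $Y_K$. The geodesics $\gamma_x$ depend in a $C^1$ way on $x$ and cross the cones transversally. Hence the inverse of $x_f|_{Y_K}$ is covered by countably many $C^1$ maps, whose Jacobian from $\ed\omega$ to $\ed A$ is $R^2$, with $R$ computed from $\tilde f$. By the area formula, $R>0$ almost everywhere on $Y_K$. Since $\ed\nu\leq\ed A$, the same formula gives $\varrho\leq R^2$ on $x_f(Y_K)$ and $\varrho=0$ on the rest of $K$, almost everywhere. Thus
\begin{align*}
	\int_K\sqrt\varrho\,\ed\omega\leq\int_{x_f(Y_K)}R\,\ed\omega=\int_{Y_K}\frac{\ed A}{R}.
\end{align*}

Approximate $\tilde f$ in $C^2$ by smooth functions, and apply proposition \ref{prop energy} to each of them with $\eta\to0$ and $\varepsilon\to0$. The smooth pieces of the resulting cuts converge to $\tilde f$ in $C^2$. For $y\in Y_K$, their rays converge to the unique ray for $\tilde f$, so their values of $R$ and $\A$ converge too. Lemma \ref{lem F}, Fatou's lemma and lemma \ref{lem W} give
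\begin{align*}
	\frac12\int_{Y_K}\frac{\ed A}{R}\leq4\pi E_0+C_0W(\tilde f).
\end{align*}
Now let $\tilde f\to f$ uniformly, with the measure of $\Sph\setminus K$ tending to $0$.
\end{proof}

\subsection{Estimate of the rate of change}

The next estimate pairs the speed $h$ of the cut with the test function $1/h$. This pairing, and the inequality \eqref{eqn DV}, are those of the Donsker--Varadhan formula for the Dirichlet form of a reversible Markov process \cite{DV75}.

\begin{proposition}\label{prop rate}
Let $f>u_0$ be continuous, $h>0$ be smooth, and $\tau>0$. Then
\begin{align*}
	\int_{\Sph}\frac1h\,\ed(\nu_{f+\tau h}-\nu_f)\leq2\int_0^\tau\big(4\pi E_0+C_0W(f+th)\big)\,\ed t.
\end{align*}
\end{proposition}
\begin{proof}
By lemma \ref{lem W}, we may assume that $f$ is smooth, and it suffices to prove the inequality for $f^\varepsilon$ with an additional error $2\eta\tau$. Note that $f^\varepsilon+th=(f+th)^\varepsilon$. By Fubini's theorem, for almost all $(e_i)$ inequality \eqref{eqn energy} holds for almost all $t\in[0,\tau]$.

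Locally near $Y_0\times[0,\tau]$, the parameterisation function is the minimum of smooth functions $G_i(y,t)$ with $\partial_tG_i=-h_i/z_i$. Here $h_i$ is the value of $h$ at the end of the ray of index $i$. Two of the $G_i$ agree along a smooth surface, because their gradients in $y$ differ. Since $\partial G_i/\partial e_i\neq0$, for almost all $(e_i)$ three of them agree only along curves. For almost every $y$, the segment $\{y\}\times[0,\tau]$ therefore misses these curves and crosses these surfaces transversally at finitely many interior points. So $t\mapsto1/h(x_{f^\varepsilon+th}(y))$ is piecewise smooth.

Between the jumps its derivative is at most $2F/R^2$, by lemma \ref{lem motion}. When the minimum passes from $G_i$ to $G_j$, the jump is $h_j^{-1}-h_i^{-1}$, and $\partial_t(G_i-G_j)>0$. By the coarea formula, the integral of the sum of the jumps with respect to $\nu$ is
\begin{align*}
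	\int_0^\tau\sum_{i<j}\int_{Y_{ij}}\Big(\frac1{h_j}-\frac1{h_i}\Big)\Big(\frac{h_j}{z_j}-\frac{h_i}{z_i}\Big)\frac{\ed\nu}{\ed A}\,\frac{\ed\ell}{|\nabla(G_i-G_j)|}\,\ed t.
\end{align*}
The inequality between arithmetic and geometric means gives
\begin{align}
	\Big(\frac1{h_j}-\frac1{h_i}\Big)\Big(\frac{h_j}{z_j}-\frac{h_i}{z_i}\Big)
	=\frac1{z_i}+\frac1{z_j}-\frac{h_i}{h_jz_i}-\frac{h_j}{h_iz_j}
	\leq(z_i^{-1/2}-z_j^{-1/2})^2.
	\label{eqn DV}
\end{align}
Both upper bounds are nonnegative and $\ed\nu\leq\ed A$. So the total change is at most twice the time integral of the left side of \eqref{eqn energy}.
\end{proof}

\section{Penrose inequality for the event horizon}\label{sec 7}

In this section, we choose the cut and prove the main theorem.

\subsection{Statement of main theorem and strategy of proof}

\begin{theorem}\label{thm main}
Let $(\M,g)$ be a censored spacetime, and let $\Sigma$ be an admissible Cauchy hypersurface with $|\Hor\cap\Sigma|>0$. Then $|\Hor\cap\Sigma|$ is finite, and the final Bondi mass satisfies
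\begin{align*}
	M_+\geq\sqrt{\frac{|\Hor\cap\Sigma|}{16\pi}}.
\end{align*}
\end{theorem}

Write $\ed\bar\omega=\ed\omega/4\pi$. In view of proposition \ref{prop density}, we need a cut for which $\nu_f$ is close to $A_0\bar\omega$ in total variation and $W(f)$ is small. We first obtain the former property exactly, and then deform the cut to gain the latter.

\subsection{Existence of late cuts with uniform measure}\label{sec 7.2}

\begin{proposition}\label{prop uniform}
For every $u_1>u_0$ there is a semiconcave function $f\geq u_1$ with $\nu_f=A_0\bar\omega$.
\end{proposition}
\begin{proof}
For $u\geq u_0$, the points $P(y,s_u(y))$ with $s_u(y)<1$ lie in a compact subset of $I^-(\scri)$. By C and compactness, there is $u^+>u$ such that this subset lies in the chronological past of every point of $C_{u^+}$. Hence for every $x\in\Sph$
\begin{align}
	s_{\{(u^+,x)\}}\leq s_u\ \text{ on }Y,\qquad s_{\{(u^+,x)\}}<s_u\ \text{ on }Y_0.
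	\label{eqn visible}
\end{align}
Put $u_2=u_1^+$ and $u_3=u_2^+$.

Let $x_1,\dots,x_n$ be distinct points of $\Sph$. For $v\in[u_1,u_3]^n$ with $v_1=u_2$, let $Z(v)$ be the finite set $\{(v_i,x_i)\}$. By \eqref{eqn visible}, $s_{Z(v)}\leq s_{u_1}$. The masses $w_i(v)=\nu_{Z(v)}(\{x_i\})$ have sum $A_0$, and they are continuous by lemma \ref{lem W}. Increasing $v_j$ does not increase $w_i$ for $i\neq j$. By \eqref{eqn visible}, $w_i=0$ if $v_i=u_1$, and $w_1=0$ if some $v_i$ equals $u_3$.

The set of $v$ with $w_i(v)\leq A_0/n$ for all $i\geq2$ is thus compact and nonempty. Take a point of it where $\sum v_i$ is maximal. There $w_1\geq A_0/n$, so all $v_i<u_3$. If $w_i<A_0/n$ for some $i\geq2$, we could increase $v_i$. Hence all $w_i$ equal $A_0/n$.

Lemma \ref{lem envelope} gives a function $f_n:\Sph\to[u_1,u_3]$ with the same measure, semiconcave uniformly in $n$. Let the points become equidistributed as $n\to\infty$. A subsequence of the $f_n$ converges uniformly to a semiconcave $f$, and $\nu_f=A_0\bar\omega$ by lemma \ref{lem W}.
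\end{proof}

\subsection{Deformation to a cut with large redshift}\label{sec 7.3}

\begin{proposition}\label{prop deform}
There is a constant $C$ such that for every $\eta\in(0,1)$ there is a semiconcave $f>u_0$ with
\begin{align*}
	W(f)\leq3\eta,\qquad\|A_0^{-1}\nu_f-\bar\omega\|\leq C\sqrt\eta,
\end{align*}
where $\|\cdot\|$ is the total variation norm.
\end{proposition}
\begin{proof}
Choose $u_1>u_0$ with $\int_Y(s_{u_1}-s_\infty)\ed y\leq\eta^2$, and let $f_0\geq u_1$ be given by proposition \ref{prop uniform}. Let $H$ be the heat operator of $\Sph$ at a time $\kappa>0$. Let $\theta_f$ be the density of $A_0^{-1}H\nu_f$ with respect to $\bar\omega$, and define
\begin{align*}
	\mathcal{S}(f)=\int_{\Sph}\Pi(\theta_f)\,\ed\bar\omega,\qquad\Pi(\theta)=\sqrt{1+(\theta-1)^2}-1.
\end{align*}
The function $\Pi$ is convex with $|\Pi'|<1$. The functional $\mathcal{S}$ is continuous under uniform convergence, and $\mathcal{S}(f_0)=0$.

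Let $\tau=\eta/n$. We define cuts $f_1,\dots,f_n$ by the implicit scheme
\begin{align}
	f_{j+1}=f_j+\tau h_j,\qquad\frac1{h_j}=2+H\big[\Pi'(\theta_{f_{j+1}})\big].
	\label{eqn scheme}
\end{align}
Each step has a solution by Schauder's theorem. Indeed the map $\chi\mapsto\Pi'(\theta_{f_j+\tau/(2+H\chi)})$ sends the closed unit ball of $C^0(\Sph)$ continuously into a compact subset of itself. The speeds $h_j$ are smooth, and $\frac13\leq h_j\leq1$. Let $f(t)$, $0\leq t\leq\eta$, be the piecewise linear path with $f(j\tau)=f_j$. By \eqref{eqn W},
\begin{align}
	\int_0^\eta W(f(t))\,\ed t\leq3\int_Y(s_{u_1}-s_\infty)\,\ed y\leq3\eta^2.
	\label{eqn average}
\end{align}
Since $\Pi$ is convex, $H$ is symmetric, and all $\nu_f$ have mass $A_0$, the scheme \eqref{eqn scheme} gives
\begin{align*}
	\mathcal{S}(f_{j+1})-\mathcal{S}(f_j)
	\leq\int\Pi'(\theta_{f_{j+1}})(\theta_{f_{j+1}}-\theta_{f_j})\,\ed\bar\omega
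	=\frac1{A_0}\int\frac1{h_j}\,\ed(\nu_{f_{j+1}}-\nu_{f_j}).
\end{align*}
By proposition \ref{prop rate} and \eqref{eqn average}, $\mathcal{S}(f_j)\leq C_1\eta$ for all $j$, where $C_1=2A_0^{-1}(4\pi|E_0|+3C_0)$.

The functions $f(t)$ have bounds and Lipschitz constants independent of $n$, so $\mathcal{S}$ is uniformly continuous on the set of all of them. For large $n$ we therefore have $\mathcal{S}(f(t))\leq2C_1\eta$ for all $t$. By \eqref{eqn average}, $W(f(t))\leq3\eta$ for some $t$. Let $f^\kappa$ be the envelope of this cut given by lemma \ref{lem envelope}, with values in $[u_1,\max f_0+1]$. Then $W(f^\kappa)\leq3\eta$, and Jensen's inequality gives
\begin{align*}
	\Pi\big(1+\|A_0^{-1}H\nu_{f^\kappa}-\bar\omega\|\big)\leq2C_1\eta,
	\qquad\text{hence}\qquad
	\|A_0^{-1}H\nu_{f^\kappa}-\bar\omega\|\leq C\sqrt\eta,
\end{align*}
where $C$ depends only on $C_1$.

The $f^\kappa$ are semiconcave uniformly in $\kappa$. Along a sequence $\kappa\to0$ they converge uniformly to a semiconcave $f\geq u_1$. By lemma \ref{lem W}, $W(f)\leq3\eta$ and $H\nu_{f^\kappa}\to\nu_f$ weakly. The total variation norm is weakly lower semicontinuous, so $f$ has the required properties.
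\end{proof}

\subsection{Proof of main theorem}

\begin{proof}[Proof of theorem \ref{thm main}]
Let $f$ be the cut of proposition \ref{prop deform}, and let $\theta\,\ed\bar\omega$ be the absolutely continuous part of $A_0^{-1}\nu_f$. Since $\sqrt\theta\geq1-|\theta-1|$, proposition \ref{prop density} with $\varrho=A_0\theta/4\pi$ gives
\begin{align*}
	4\pi\sqrt{\frac{A_0}{16\pi}}\,(1-C\sqrt\eta)\leq4\pi E_0+3C_0\eta.
\end{align*}
Letting $\eta\to0$, we obtain $E(u_0)\geq\sqrt{A/16\pi}$. This holds for every $0<A<|\Hor\cap\Sigma|$ and all sufficiently large $u_0$. So $E_+\geq\sqrt{|\Hor\cap\Sigma|/16\pi}$, and in particular the area is finite. The Bondi frame was arbitrary, and the theorem follows.
\end{proof}

\section{Radiated energy and trapped surfaces}\label{sec 8}

In this section, we draw the two conclusions for which Hawking and Penrose used inequality \eqref{eqn 1.1}. Let $(\M,g)$ be censored, and suppose that its Cauchy hypersurfaces have one end. By remark \ref{rem one end}, every smooth spacelike Cauchy hypersurface $\Sigma$ is admissible. Theorem \ref{thm main} thus bounds the total horizon area by $16\pi M_+^2$ at all times.

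The energy radiated through $\scri$ after a smooth cut $C_f$ is $E(f)-E_+$, so the following is immediate.

\begin{corollary}
If $|\Hor\cap\Sigma|>0$, the energy radiated through $\scri$ after $C_f$ is at most $E(f)-\sqrt{|\Hor\cap\Sigma|/16\pi}$.
\end{corollary}

For example, if $\Sigma$ contains two black holes, each of area at least $16\pi M^2$, and $E(f)\leq2M$, then at most the fraction $1-2^{-1/2}$ of $E(f)$ is radiated. This is Hawking's bound, and it holds whether or not the black holes merge or become stationary.

\begin{corollary}
Let $\mathcal{D}\subset\Sigma$ be a compact domain whose smooth boundary has nonpositive outer future null expansion. Let $A_{\min}$ be the infimum of $|\partial\mathcal{D}'|$ over compact sets $\mathcal{D}\subset\mathcal{D}'\subset\Sigma$. Then $A_{\min}\leq16\pi M_+^2$.
\end{corollary}
\begin{proof}
The black hole region meets $\Sigma$ in a compact set whose boundary lies in $\Hor\cap\Sigma$. By theorem \ref{thm main}, it suffices to recall why this set contains $\mathcal{D}$. Otherwise, foliate $\scri$ by smooth cuts, and let $C_f$ be the first cut meeting $J^+(\mathcal{D})$, which exists by B. Then $J^+(\mathcal{D})$ is disjoint from $I^-(C_f)$, and there is a ray from $\partial\mathcal{D}$ to $C_f$ along the outer null normal. At an interior point of this ray, the outgoing null hypersurface of $\partial\mathcal{D}$ is smooth and touches the sheet of $C_f$ from the future. Its expansion is therefore at least that of the sheet, which is positive by \eqref{eqn R}. This contradicts the Raychaudhuri equation.
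\end{proof}

\appendix

\section{Proof of lemma \ref{lem area}}\label{appen area}

\begin{proof}
The compact sets $\overline{\Sigma\cap I^-(\scri)}\setminus I^-(C_u)$ decrease in $u$, and their intersection lies in $\Hor\cap\Sigma$. So they lie in the open set $I^-(Q)$ for large $u$. They contain $N_f\cap\Sigma$ for $f\geq u$, which proves the first claim.

Next we show that
\begin{align}
	|\Hor\cap\Sigma|\leq\liminf_{u\to\infty}|N_u\cap\Sigma|.
	\label{eqn lsc}
\end{align}
From each $p\in\Hor\cap\Sigma$ a null generator of $\Hor$ runs to the future, see \cite{HE73}. The chronological past of a nearby point of this generator lies in $I^-(\scri)$. Hence, in any chart of $\Sigma$, there is an open ball in $I^-(\scri)$ with $p$ on its boundary. Let $K\subset\Hor\cap\Sigma$ be a compact subset of one chart on which the radius can be taken to be a fixed $d>0$, and write the centres as $p+d\,n(p)$. Let $0<d'<d$. The points $p+d'n(p)$ lie in a compact subset of $I^-(\scri)$, hence in $I^-(C_u)$ for large $u$. Then the segment from $p$ to $p+d'n(p)$ meets $N_u$ at some point $w(p)$. For $p,p'\in K$ we have $n(p)\cdot(p'-p)\leq|p-p'|^2/2d$, so, as in \cite{F59},
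\begin{align*}
	(w(p)-w(p'))\cdot(p-p')\geq(1-d'/d)|p-p'|^2.
\end{align*}
Thus $K$ is the image of a subset of $N_u\cap\Sigma$, within distance $d'$ of $K$, under a map with Lipschitz constant $(1-d'/d)^{-1}$ in the chart. We can exhaust the measure of $\Hor\cap\Sigma$ by finite disjoint unions of such sets $K$, in charts where the metric is as close to Euclidean as we wish. Letting $d'\to0$ proves \eqref{eqn lsc}.

Now let $u$ be large, and let $Y_0(u)$ be the set $Y_0$ defined with $u$ in place of $u_0$. A ray from $N_u\cap\Sigma$ to $C_u$ starts in $I^-(Q)$, so it leaves $J^-(Q)$ at a point $P(y,s_u(y))$ with $y\in Y_0(u)$. Different rays leave at different points, because they cannot cross at interior points. The crossings of $\gamma_x$ with $\Sigma$ and with the cones depend smoothly on $x$, with Jacobian $R^2$, and $R$ increases along the ray by \eqref{eqn R}. The area formula gives
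\begin{align*}
	|N_u\cap\Sigma|\leq\int_{Y_0(u)}\A(y,s_u(y))\,\ed y.
\end{align*}
Finally $\int_Y(\A(y,s_u)-\A(y,s_\infty))\,\ed y\to0$ as $u\to\infty$, by monotone convergence. Together with \eqref{eqn lsc}, this proves the second claim.
\end{proof}

\end{document}
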